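\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}

\title{Self-Correlations of $2$-Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Cohen--Lenstra--Gerth heuristic describes the $2$-part of the class group of one random imaginary quadratic field. We determine how these groups correlate under additive shifts. For any fixed distinct integers $h_1,\dots,h_g$, we prove that the groups $2\,\mathrm{Cl}(\Q(\sqrt{-n-h_i}))[2^\infty]$ are asymptotically independent, each with the Cohen--Lenstra distribution. The result is unconditional and holds in natural density.
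\end{abstract}

\maketitle

\section{Introduction}

Class groups of imaginary quadratic fields have been tabulated since the time of Gauss, and the tables invite a basic question: what does one class group reveal about its neighbors? For the \emph{sizes} of these groups, the question leads to shifted convolution sums. Kumaraswamy~\cite{Kum} evaluated such sums under congruence restrictions. Walker~\cite{Wal} then proved that the Hurwitz class numbers satisfy
\begin{equation}\label{eq:walker}
\sum_{n\le X}H(n)H(n+\ell)=c_\ell X^2+O_{\ell,\epsilon}\big(X^{\frac53+\epsilon}\big)
\end{equation}
for every $\ell\ge1$, with an explicit constant $c_\ell$.

The size of a class group is governed by a value $L(1,\chi)$, which is close on average to a periodic function of the discriminant. The \emph{structure} of the group lies deeper. Cohen and Lenstra~\cite{CL} predicted the distribution of its odd part. Gerth~\cite{Ger} extended the prediction to
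\[
\cG(n):=2\,\mathrm{Cl}\big(\Q(\sqrt{-n})\big)[2^\infty],
\]
which is the piece of the Sylow $2$-subgroup left undetermined by genus theory. He conjectured that a finite abelian $2$-group $\Gamma$ occurs with density
\[
\mu(\Gamma):=\frac{1}{\#\mathrm{Aut}(\Gamma)}\prod_{j\ge1}(1-2^{-j}).
\]
Fouvry and Kl\"uners~\cite{FK} established the predicted law for the rank of $\cG(n)$, and Smith~\cite{Smi17,Smi22} proved the full conjecture.

Much less is known about joint distributions. Xu and Zhu~\cite{XZ} recently proved independence of $4$-ranks for multiplicatively related fields $\Q(\sqrt{-d})$ and $\Q(\sqrt{-d_0d})$. We have found no result in the literature giving the joint law of $\cG(n)$ and $\cG(n+\ell)$. The difficulty resembles that of Chowla's conjecture. The group $\cG(n)$ depends on every prime factor of $n$, and Smith's method moves these factors through a grid, which destroys all control over the factorization of $n+\ell$.

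Our main theorem settles the question for any number of shifts.

\begin{theorem}\label{thm:main}
Fix distinct integers $h_1,\dots,h_g$ and finite abelian $2$-groups $\Gamma_1,\dots,\Gamma_g$. The positive integers $n$ for which
\[
\cG(n+h_i)\cong\Gamma_i\qquad(1\le i\le g)
\]
have natural density $\mu(\Gamma_1)\cdots\mu(\Gamma_g)$. They have the same relative density in every fixed arithmetic progression.
\end{theorem}

In particular, every finite pattern of groups occurs at consecutive integers with positive density. The case $g=1$ recovers Smith's theorem, which our proof does not use. The case $g=2$ shows that his theorem holds in almost all intervals of any growing length.

\begin{corollary}\label{cor:short}
Fix $\Gamma$ and let $h=h(X)\le X$ tend to infinity. For all but $o(X)$ integers $x\le X$, we have
\[
\#\{x<n\le x+h:\cG(n)\cong\Gamma\}=(\mu(\Gamma)+o(1))h.
\]
\end{corollary}

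We can also divide the main term of~\eqref{eq:walker} according to group structure.

\begin{corollary}\label{cor:hurwitz}
For fixed $\ell\ge1$, $\Gamma_1$, and $\Gamma_2$, we have
\[
\sum_{\substack{n\le X\\ \cG(n)\cong\Gamma_1,\ \cG(n+\ell)\cong\Gamma_2}}H(n)H(n+\ell)=\mu(\Gamma_1)\mu(\Gamma_2)\,c_\ell X^2+o(X^2).
\]
\end{corollary}

We give no rate of convergence, and our method says nothing about the odd part of the class group.

\section*{Methodology and Outline}

We never prove equidistribution for the symbols attached to the largest prime factors of $n+h_i$. We show instead that they carry too little information to create a correlation. Each cofactor $m$ will be shared by many integers $n+h_i=em$, where $e$ is a product of small primes. The uncontrolled information about all the groups $\cG(em)$ fits into a short \emph{transcript} of $m$. For a fixed transcript, the primes of $m$ of medium size make a correlation exponentially unlikely, so we can afford to sum over all transcripts.

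In \S\ref{sec:fox}, we present $\cG(n)$ by a $2$-adic R\'edei matrix and reduce Theorem~\ref{thm:main} to a correlation estimate. The use of Fox derivatives here comes from the theory of arithmetic Milnor invariants (cf.~\cite{Mor}). In \S\ref{sec:bilinear}, we prove a bilinear estimate for the entries of this matrix. It is modeled on Smith's classes and symbols of primes~\cite[I, \S3, \S5]{Smi22}. The principle that symbols of top order can overwhelm all terms of lower order is also due to Smith. Section~\ref{sec:random} contains the linear algebra over $\F_2$, and \S\ref{sec:transcripts} treats a single cofactor $m$.

In \S\ref{sec:hypergraph}, we arrange the tuples $(n+h_1,\dots,n+h_g)$ into a hypergraph whose vertices carry the cofactors. Dilating a correlation by small primes and then comparing entropy with a large deviation bound is the strategy of Tao~\cite{Tao}. The resulting divisibility graphs were developed in~\cite{HR,Pil,Ope}. Our dilations are rational numbers, chosen so that a vertex sees many more small primes than the logarithm of the size of the window around it. We complete the proofs in \S\ref{sec:proofs}.

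\section{Class Groups via Fox Derivatives}\label{sec:fox}

We may assume that all $h_i\ge0$. Throughout, $X\to\infty$ and
\[
L=\log\log X,\quad r=\lfloor L^{0.001}\rfloor,\quad t=\lfloor L^{0.03}\rfloor,\quad \lambda=\lfloor L^{0.6}\rfloor,\quad s=\lfloor L^{0.99}\rfloor.
\]
We also set $J_0=\lfloor\log\log\log L\rfloor$ and $J=J_0^2$. Implied constants may depend on the shifts and on the data fixed in Proposition~\ref{prop:correlation}.

\subsection{A $2$-adic R\'edei Matrix}

Let $\Omega_0=\Q(\sqrt{-1},\sqrt p:p\le X^2)$. Fix a finite Galois $2$-extension $\Omega/\Q$, unramified at primes larger than $X^2$, which contains every quadratic extension of $\Omega_0$ unramified at those primes and the Hilbert $2$-class field of each $\Q(\sqrt{-n})$ with $n\le X^2$. Fix a prime of $\Omega$ over each $p\le X^2$.

For odd $p$, let $\tau_p$ generate the inertia group. Choose $\tau_{-1},\tau_2$ in the inertia group at $2$ which generate $\mathrm{Gal}(\Q(\zeta_8)/\Q)$, and say that both indices $-1,2$ \emph{belong to} $2$. An odd prime belongs to itself. The $\tau_\iota$ generate the Frattini quotient $\mathrm{Gal}(\Omega_0/\Q)$, so they generate $\mathrm{Gal}(\Omega/\Q)$. Let $\mathfrak F$ be the free group on these symbols. For each $p$, fix a word $\phi_p\in\mathfrak F$ representing a Frobenius element at the chosen prime.

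The Fox derivatives $\partial_\iota:\mathfrak F\to\Z[\mathfrak F]$ of~\cite{Fox} have the property that every crossed homomorphism $\mathsf c$ on $\mathfrak F$ satisfies
\begin{equation}\label{eq:fox}
\mathsf c(\phi)=\sum_\iota(\partial_\iota\phi)\,\mathsf c(\tau_\iota).
\end{equation}
Let $\chi_n$ be the character of $\Q(\sqrt{-n})$, extended linearly to $\Z[\mathfrak F]$. List the ramified primes $S(n)$ in increasing order, and factor the discriminant into prime discriminants $q^*$. Define a matrix $M(n)$ indexed by $S(n)$ by
\[
M(n)_{pq}=\sum_{\substack{\iota\text{ belongs to }q\\ \chi_n(\tau_\iota)=-1}}\chi_n(\partial_\iota\phi_p)\qquad(p\ne q),
\]
with the diagonal chosen so that each row sums to zero. Let $M^\circ(n)$ be obtained by deleting the last row and column.

\begin{lemma}\label{lem:redei}
The cokernel of $M^\circ(n)$ over $\Z_2$ is isomorphic to $\cG(n)$. For $p\neq q$ we have $(-1)^{M(n)_{pq}}=(\frac{q^*}{p})$. The rows of $M(n)$ indexed by primes dividing the square-free part of $n$ sum to $0 \bmod 2$.
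\end{lemma}

\begin{proof}
Let $C$ be the Sylow $2$-subgroup of the class group. The Hilbert $2$-class field has group $C\rtimes\{\pm1\}$ over $\Q$; write the image of $\phi$ as $(\mathsf c(\phi),\chi_n(\phi))$. Inertia groups meet $C$ trivially. Thus $\mathsf c(\tau_\iota)=0$ if $\chi_n(\tau_\iota)=1$, and otherwise $\mathsf c(\tau_\iota)=\mathsf c_q$ depends only on the prime $q$ to which $\iota$ belongs.

Put $\epsilon_p=(1-\chi_n(\phi_p))/2$. By~\eqref{eq:fox} for $\chi_n-1$, the sum of $\chi_n(\partial_\iota\phi_p)$ over all $\iota$ with $\chi_n(\tau_\iota)=-1$ equals $\epsilon_p$. The prime $\mathfrak p$ over $p\in S(n)$ has Artin symbol $\phi_p(\mathsf c_p,-1)^{\epsilon_p}$, so
\[
[\mathfrak p]=\mathsf c(\phi_p)-\epsilon_p\mathsf c_p=\sum_qM(n)_{pq}\mathsf c_q.
\]

Let $\Lambda\subset\Z_2^{S(n)}$ consist of the vectors with sum zero. The map $(a_q)\mapsto\sum a_q\mathsf c_q$ sends $\Lambda$ onto $C$, since the $(\mathsf c_q,-1)$ generate $C\rtimes\{\pm1\}$. By genus theory $C$ has rank $\#S(n)-1$, so the kernel $\Lambda'$ lies in $2\Lambda$, and the preimage of $C[2]$ is $\frac12\Lambda'$.

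The classes $[\mathfrak p]$ generate $C[2]$, and their sum over the square-free part of $n$ vanishes. This gives the last assertion. It also shows that the last class is redundant (if $S(n)=\{2\}$, then $C=0$). By Nakayama's lemma the remaining rows generate $\frac12\Lambda'$. Hence the cokernel is $C/C[2]\cong2C$. The formula modulo $2$ follows from~\eqref{eq:fox} applied to the character of $\Q(\sqrt{q^*})$.
\end{proof}

\subsection{Reduction to a Correlation Estimate}

Write
\[
\rho_j(n)=\dim_{\F_2}2^{j-1}\cG(n)/2^j\cG(n),
\]
so that $\rho_1(n)$ is the corank of $M^\circ(n) \bmod 2$. For $k\ge2$ and each square matrix over $\Z/2^{k-1}\Z$, fix invertible matrices over $\Z_2$ which bring it to Smith normal form. Apply these to $M^\circ(n)$. The diagonal block which vanishes modulo $2^{k-1}$ has size $\rho_{k-1}(n)$. Dividing it by $2^{k-1}$ gives a matrix
\begin{equation}\label{eq:Bk}
\mathsf B_k(n)=\big(2^{1-k}u_a^\top M^\circ(n)w_b\big)_{a,b}\bmod 2
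\end{equation}
of corank $\rho_k(n)$. The vectors $u_a,w_b$ depend only on $M(n)\bmod2^{k-1}$. Modulo $2$, the $u_a$ are independent left null vectors of $M^\circ(n)$, and the $w_b$ are independent right null vectors.

Let $\mathsf P(b\mid a)$ be the probability that a uniform $a\times a$ matrix over $\F_2$ has corank $b$, and let $\mathsf P(b\mid\infty)$ be its limit as $a\to\infty$.

\begin{proposition}\label{prop:correlation}
Fix $k\ge1$ and a periodic function $F_0:\Z\to[-1,1]$. Let $F_2(n),\dots,F_g(n)\in[-1,1]$ be functions of the matrix $M(n)\bmod2^k$. If $k=1$, fix $\rho_1\geq 0$ and put
\[
F_1(n)=\one_{\rho_1(n)=\rho_1}-\mathsf P(\rho_1\mid\infty).
\]
If $k\ge2$, fix $\rho_1,\dots,\rho_{k-1}$ and a non-zero square matrix $\Xi$ over $\F_2$ of size $\rho_{k-1}$. Put $F_1(n)=(-1)^{\sum\Xi_{ab}\mathsf B_k(n)_{ab}}$ if $\rho_j(n)=\rho_j$ for all $j<k$, and $F_1(n)=0$ otherwise. In either case,
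\[
\sum_{n\le X}F(n)=o(X),\qquad\text{where }F(n):=F_0(n)\prod_{i=1}^gF_i(n+h_i).
\]
\end{proposition}

We keep this notation until the proposition is proved in \S\ref{sec:proofs}.

\section{A Bilinear Estimate for Higher Symbols}\label{sec:bilinear}

Let $\cV$ be a set of $O(s)$ primes $v\le e^L$, all congruent to $1\bmod4$, and let $G=\mathrm{Gal}(\Q(\sqrt v:v\in\cV)/\Q)$. For odd primes $p,q$, let $[p,q]$ be the image of $\partial_q\phi_p$ in $\F_2[G]$. Define two sets of primes by
\[
\cR=\{q:\tfrac L4<\log\log q\le\tfrac L3\},\qquad \cR'=\{q:\tfrac L2<\log\log q\le\tfrac{2L}3\}.
\]

\begin{proposition}\label{prop:bilinear}
Let $\pi:G\to G_0$ be a surjection whose kernel has fixed field $K$. Let $\alpha\ne\alpha'$ be linear forms on $\F_2[G_0]$. If $a_q,b_{q'}$ are bounded by $1$ and supported on primes which split completely in $K$, then
\[
\Big|\sum_{q\in\cR}\sum_{q'\in\cR'}\frac{a_qb_{q'}}{qq'}(-1)^{\alpha(\pi[q,q'])+\alpha'(\pi[q',q])}\Big|\le\exp(-e^{L/5}).
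\]
\end{proposition}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $\exp\exp(L^{0.995})$. The degree $n_K$ and the logarithm of the discriminant $d_K$ are $2^{O(s)}$. Thus $d_K$, $n_K^{n_K}$, $(2\log X)^{n_K}$, and the ray class number of $K$ modulo $8\infty$ are moderate.

For a split prime $q$, let $\mathfrak q$ be the prime of $K$ below our chosen prime of $\Omega$. The \emph{class} of $q$ consists of the ray class of $\mathfrak q$ modulo $8\infty$ and the elements $\pi[q,v]$ for $v\in\cV$. The number of classes is moderate. It therefore suffices to prove the bound $\exp(-e^{L/4}/3)$ when $q$ lies in the class of a fixed $q_1\in\cR$ and $q'$ lies in that of a fixed $q_1'\in\cR'$. Write $\mathfrak q\mathfrak q_1^{-1}=(\gamma_q)$ and $\mathfrak q'{\mathfrak q_1'}^{-1}=(\gamma_{q'})$ with generators congruent to $1\bmod8\infty$, taking $\gamma_{q_1}=\gamma_{q_1'}=1$.

We first prove a reciprocity law. For $q\ne q_1$, fix square roots of the conjugates $\sigma\gamma_q$, where $\sigma\in G_0$. The rule
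\[
\phi\sqrt{\sigma\gamma_q}=(-1)^{\mathsf c(\phi)_{\phi\sigma}}\sqrt{\phi\sigma\gamma_q}
\]
defines a crossed homomorphism $\mathsf c(\phi)=\sum_\sigma\mathsf c(\phi)_\sigma\sigma$ with values in $\F_2[G_0]$. The field generated by these roots is unramified outside $\cV\cup\{q,q_1\}$, so $\mathsf c(\tau_\iota)=0$ for all other $\iota$. Since $\sigma\gamma_q$ has odd valuation at $\mathfrak q$ or $\mathfrak q_1$ only when $\sigma=1$, we have $\mathsf c(\tau_q)=\mathsf c(\tau_{q_1})=1$. By~\eqref{eq:fox},
\[
\mathsf c(\phi_{q'})=\pi[q',q]+\pi[q',q_1]+\sum_{v\in\cV}\pi[q',v]\,\mathsf c(\tau_v).
\]
Add the same identity for $q_1'$. The sums over $v$ cancel, leaving
\begin{equation}\label{eq:double-difference}
\pi\big([q',q]+[q',q_1]+[q_1',q]+[q_1',q_1]\big)=\sum_\sigma\epsilon_\sigma\sigma,\qquad(-1)^{\epsilon_\sigma}=\Big(\frac{\sigma\gamma_q}{\gamma_{q'}}\Big).
\end{equation}
This holds trivially for $q=q_1$. Quadratic reciprocity in $K$ and $\sigma^2=1$ give
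\[
\Big(\frac{\sigma\gamma_q}{\gamma_{q'}}\Big)=\Big(\frac{\gamma_{q'}}{\sigma\gamma_q}\Big)=\Big(\frac{\sigma\gamma_{q'}}{\gamma_q}\Big).
\]
Hence the left side of~\eqref{eq:double-difference} is unchanged when all four brackets are reversed.

Let $\theta_q$ be the product of the $\sigma\gamma_q$ over the non-empty set of $\sigma$ with $(\alpha+\alpha')(\sigma)=1$. Let $\psi_q$ be the Hecke character of $K(\sqrt{\theta_q})/K$, taken modulo $qq_1$. We have shown that the sign in the proposition equals $\psi_q(\mathfrak q')$, up to factors depending on $q$ alone or $q'$ alone. Absorb these into $a_q$ and $b_{q'}$.

Put $z=\exp(e^{L/2})$ and $\omega(y)=e^{-y/X}-e^{-y/z}\geq 0$. By Cauchy--Schwarz and positivity, the square of our sum is
\[
\ll L\sum_{\mathfrak a\subset\mathcal O_K}\frac{\omega(N\mathfrak a)}{N\mathfrak a}\Big|\sum_q\frac{a_q}q\psi_q(\mathfrak a)\Big|^2.
\]
The diagonal terms contribute $O(L(2\log X)^{n_K}\exp(-e^{L/4}))$. For $q\ne\tilde q$, the character $\psi=\psi_q\psi_{\tilde q}$ ramifies above $q$ or $\tilde q$, so it is non-principal. Therefore
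\[
\sum_{\mathfrak a}\frac{\psi(\mathfrak a)\omega(N\mathfrak a)}{N\mathfrak a}=\frac1{2\pi i}\int_{(-1/2)}L(1+w,\psi)\Gamma(w)(X^w-z^w)\,dw.
\]
The convexity bound~\cite{Rad}, with at most $3n_K$ Euler factors removed, gives
\[
|L(\tfrac12+iy,\psi)|\le e^{O(n_K)}d_K^{1/2}\big(q\tilde qq_1(2+|y|)\big)^{n_K/2}.
\]
The integral is thus at most $z^{-1/2}\exp(2n_Ke^{L/3})$ times a moderate quantity. This is less than $z^{-1/3}$, which completes the proof.
\end{proof}

\section{Random R\'edei Matrices}\label{sec:random}

All linear algebra in this section is over $\F_2$. Fix $L/2\le N\le2L$ and subsets $\cZ\subset\cP\subset\cV$ with $\#\cZ=10r$ and $\#\cP=s$.

A \emph{datum} consists of an $N\times N$ matrix $R$, at most $2r$ border columns $Y$ and equally many border rows $Y'$ of length $N$, and vectors $x_v\in\F_2^N$ for $v\in\cV$. Its \emph{background} is everything except the $x_p$ with $p\in\cP$. For $e\subset\cV$ and a square \emph{corner} matrix $\mathsf C$ of the appropriate size, put
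\[
\mathsf M(e,\mathsf C)=\begin{pmatrix}R+\diag(\sum_{v\in e}x_v)&Y_e\\ Y_e'&\mathsf C\end{pmatrix}.
\]
Here $Y_e$ and $Y_e'$ are obtained by adjoining the $x_v$, $v\in e$, to $Y$ as columns and to $Y'$ as rows.

A \emph{pattern} is a list of at most $t$ pairs $(e_j,\mathsf C_j)$, in which the $e_j$ are distinct subsets of $\cV\setminus\cP$ of size at most $k+J$. There are $2^{O(tr^2)}\le2^{t^{1.1}}$ patterns. For $x\in\F_2^N$, let $\mathsf M_j(x)$ be the matrix $\mathsf M(e_j\cup\{p\},\mathsf C_j)$, $p\in\cP$, with $x$ in place of $x_p$. It depends only on $x$, the pattern, and the background.

Put $f(\mathsf M)=\one_{\corank\mathsf M=\rho_1}-\mathsf P(\rho_1\mid\infty)$. Let $\rho'=\rank\Xi$, or $\rho'=1$ if $k=1$. A \emph{null tensor} of $\mathsf M$ is a tensor $\Theta=\sum_{a\le\rho'}u_a\otimes w_a$, in which the $u_a$ are independent left null vectors and the $w_a$ are independent right null vectors. We attach to it the $\lambda\times\lambda$ matrix
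\begin{equation}\label{eq:theta-tilde}
\widetilde\Theta(i,i')=\sum_a\big(u_a(i)+u_a(i')\big)\big(w_a(i)+w_a(i')\big),\qquad1\le i\le\lambda<i'\le2\lambda.
\end{equation}

A datum is \emph{good} if it has the following properties.
\begin{enumerate}
\item[(G1)] Every non-empty pattern satisfies $|\E_x\prod_jf(\mathsf M_j(x))|\le2^{-t}$, where $x$ is uniform in $\F_2^N$.
\item[(G2)] Suppose each $p\in\cP$ is assigned a pattern whose matrices $\mathsf M_j(x_p)$ all have corank $\rho_1$, together with a null tensor $\Theta_{p,j}$ of each of them. After at most $s/t$ elements $p$ are removed, the remaining $\widetilde\Theta_{p,j}$ are linearly independent.
\item[(G3)] For $1\le i\le\lambda<i'\le2\lambda$, the vectors $(x_v(i))_{v\in\cZ}$ and $(x_v(i'))_{v\in\cZ}$ are linearly independent.
\end{enumerate}

We define a \emph{random datum} as follows. The $x_v$, the border rows $y_j$, and one further vector $x_{-1}$ are independent and uniform. The $j$-th border column is prescribed in advance to be $y_j$, or $y_j+x_{-1}$, or (for at most one $j$) $x_{-1}$. Finally, $R$ is uniform subject to
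\[
R+R^\top=\mathsf A:=x_{-1}x_{-1}^\top+\diag(x_{-1}).
\]

\begin{proposition}\label{prop:good-data}
A random datum is good with probability at least $1-2^{-5r}$.
\end{proposition}

The proof rests on a first moment computation, in which only $R$ is random.

\begin{lemma}\label{lem:first-moment}
Fix vectors $z_1,\dots,z_\nu$ and symmetric matrices $\mathsf D_1,\dots,\mathsf D_\nu$, any two of which are equal or differ by a matrix of rank at least $N/4$. Consider the equations $(R+\mathsf D_i)w_i=z_i$.
\begin{enumerate}
\item[a.] An independent tuple $(w_i)$ is a solution with probability $2^{-\nu N+\binom\nu2}$ if
\begin{equation}\label{eq:compatibility}
w_i^\top(\mathsf A+\mathsf D_i+\mathsf D_j)w_j=w_i^\top z_j+w_j^\top z_i\qquad(i<j),
\end{equation}
and with probability $0$ otherwise.
\item[b.] Call $(w_i)$ admissible if the vectors attached to each single matrix $\mathsf D$ are independent. The expected number of admissible but dependent solutions is at most $2^{3\nu^2-N/4}$.
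\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $R$ is uniform in a coset of the symmetric matrices $S$. For independent $w_i$, the image of $S\mapsto(Sw_i)$ consists of all $(z_i')$ with $w_i^\top z_j'=w_j^\top z_i'$. This gives (a).

For (b), fix a maximal independent subfamily, of size $\nu'$, and the expressions for the other vectors in terms of it. There are at most $2^{\nu+\nu^2}$ choices. Let $w_j=\sum c_iw_i$ be one such expression. The equations force
\[
\sum c_i(\mathsf D_i+\mathsf D_j)w_i=z_j+\sum c_iz_i.
\]
By admissibility, some $i$ has $c_i=1$ and $\mathsf D_i\ne\mathsf D_j$. This leaves at most $2^{\nu'N-N/4}$ choices for the subfamily, and we apply (a) to each.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good-data}]
Property (G3) fails with probability at most $3\lambda^22^{-10r}$. For the other two, take further independent uniform vectors $x,x'$. Call the vectors $x_{-1}$, $y_j$, $x_v$ ($v\notin\cP$), $x$, $x'$ \emph{generic} if each non-empty sum of them has at least $N/3$ non-zero coordinates. Since there are $O(s)$ vectors, Hoeffding's inequality shows that this fails with probability at most $2^{-N/20}$.

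Fix generic vectors and a pattern, and consider the at most $2t$ matrices $\mathsf M_j(x),\mathsf M_j(x')$. Fix the $O(r)$ border coordinates of a null vector of one of them. Its first $N$ coordinates then satisfy an equation as in Lemma~\ref{lem:first-moment}. For a right null vector, $\mathsf D$ is the diagonal matrix added to $R$. For a left null vector, it is that matrix plus $\mathsf A$. By genericity, the matrices $\mathsf D$ arising from different kernels differ by rank at least $N/3-1$. The border columns are independent, as are the border rows, so each kernel injects into the first $N$ coordinates.

\emph{Property \textup{(G1)}.} Let $I_\nu(\mathsf M)$ count independent $\nu$-tuples of right null vectors. Attach an integer $0\le\nu_{\mathsf M}\le t+1$ to each of our matrices. We claim that
\begin{equation}\label{eq:moments}
\E_R\prod_{\mathsf M}I_{\nu_{\mathsf M}}(\mathsf M)=1+O(2^{-N/5}).
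\end{equation}
Put $\nu=\sum\nu_{\mathsf M}=O(t^2)$, and let $b=O(\nu r)$ be the total number of border coordinates. Fix these in one of $2^b$ ways. Dependent tuples are negligible by Lemma~\ref{lem:first-moment}(b). Independent tuples must satisfy~\eqref{eq:compatibility} and $b$ independent affine equations from the border rows.

Detect these conditions by characters. A non-trivial character involving only the affine equations has mean zero. One involving the pair $(i,j)$ in~\eqref{eq:compatibility} has mean at most $2^{-\rank(\mathsf A+\mathsf D_i+\mathsf D_j)}\le2^{-N/4}$ in absolute value, as we see by averaging over $w_i,w_j$ first. Thus $2^{\nu N-b-\binom\nu2}(1+O(2^{-N/5}))$ independent tuples satisfy the conditions, and Lemma~\ref{lem:first-moment}(a) gives~\eqref{eq:moments}.

Next, put $a_\nu=2^{\binom{\nu-\rho_1}2}\binom\nu{\rho_1}_2/\#\mathrm{GL}_\nu(\F_2)\ll2^{-\nu^2/2}$. The Gaussian binomial identity
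\[
\sum_{i\le j}(-1)^i2^{\binom i2}\binom ni_2=(-1)^j2^{\binom{j+1}2}\binom{n-1}j_2\qquad(n\ge1)
\]
implies that
\[
\Big|\one_{\corank\mathsf M=\rho_1}-\sum_{\nu=\rho_1}^t(-1)^{\nu-\rho_1}a_\nu I_\nu(\mathsf M)\Big|\le a_{t+1}I_{t+1}(\mathsf M).
\]
Applying this to large uniform matrices gives $\sum_{\nu\ge\rho_1}(-1)^{\nu-\rho_1}a_\nu=\mathsf P(\rho_1\mid\infty)$. Now apply it to our matrices, one factor at a time, and use~\eqref{eq:moments}. Any $j$ of them all have corank $\rho_1$ with probability $\mathsf P(\rho_1\mid\infty)^j+O(2^{-t^2/2+O(t)})$. Averaging over the vectors, we obtain
\[
\E\Big|\E_x\prod_jf(\mathsf M_j(x))\Big|^2=\E\prod_jf(\mathsf M_j(x))f(\mathsf M_j(x'))\ll2^{-t^2/3}.
\]
By Chebyshev's inequality and a union bound over patterns, (G1) fails with probability at most $2^{-t}$.

\emph{Property \textup{(G2)}.} Fix a pattern of length $t'\ge1$ and put $\nu=2\rho't'$. If every $\mathsf M_j(x)$ has corank $\rho_1$, a \emph{frame} for $x$ is a choice of $\rho'$ independent left null vectors and $\rho'$ independent right null vectors for each $j$. Otherwise $x$ has no frames. The \emph{trace} of a frame is the element of $\F_2^{2\lambda\nu}$ listing the first $2\lambda$ coordinates of its vectors. Let $\Phi(z)$ be the mean over $x$ of the number of frames with trace $z$.

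The sum $\sum_z\Phi(z)^2$ is the mean number of pairs of frames, for $x$ and $x'$, with equal traces. Each $x$ has $2^{O(t)}$ frames, so non-generic vectors contribute at most $2^{O(t)-N/20}$ to its expectation. Equality of traces removes $2\lambda\nu$ free coordinates. Since $\lambda\nu=o(N)$, Lemma~\ref{lem:first-moment} gives $\E\sum_z\Phi(z)^2\le2^{-2\lambda\nu+O(t^2)}$. Outside a set of backgrounds of probability $2^{-t}$, every pattern therefore satisfies
\begin{equation}\label{eq:collision}
\sum_z\Phi(z)^2\le2^{-2\lambda\nu+t^3}.
\end{equation}
Fix such a background.

Let $U$ be a space of $\lambda\times\lambda$ matrices with $\dim U\le st$. Each $z\in\F_2^{2\lambda\nu}$ determines matrices $\widetilde\Theta_1,\dots,\widetilde\Theta_{t'}$ by~\eqref{eq:theta-tilde}. Take $z$ uniform, and pair a non-empty sum of these matrices with a matrix $S$. Choose one term $u\otimes w$ occurring in the sum. As a function of $(u(i))_{i\le\lambda}$ and $(w(i'))_{\lambda<i'\le2\lambda}$, the pairing is the bilinear form $S$ plus an affine function. At most $2^{\lambda^2/2}$ matrices have rank below $\lambda/4$. Hence the sum lies in $U$ with probability at most
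\[
\E_{S\in U^\perp}2^{-\rank S}\le2^{-\lambda/4}+2^{st-\lambda^2/2}\le2^{1-\lambda/4}.
\]
By~\eqref{eq:collision} and Cauchy--Schwarz, the probability that $x$ has a frame whose $\widetilde\Theta_j$ are dependent modulo $U$ is at most
\begin{equation}\label{eq:failure}
\big(2^{t+1-\lambda/4}\cdot2^{t^3}\big)^{1/2}\le2^{-\lambda/10}.
\end{equation}

Finally, specify a pattern for each $p\in\cP$, and specify each $\Theta_{p,j}$ by its position in the lexicographic list of the at most $2^{\rho_1^2}$ null tensors. There are at most $2^{2st^{1.1}}$ specifications. Fix one and reveal the $x_p$ in turn. Say that $p$ \emph{fails} if its matrices have corank $\rho_1$, its specified tensors exist, and the $\widetilde\Theta_{p,j}$ are dependent modulo those already found. By~\eqref{eq:failure}, more than $s/t$ failures occur with probability at most $2^{s-\lambda s/(10t)}$. Summing over specifications gives less than $2^{-t}$. Removing the elements which fail proves (G2).
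\end{proof}

\section{Good Integers and Their Transcripts}\label{sec:transcripts}

By the Landau--Page theorem, there is an absolute $c>0$ such that at most one real primitive character of conductor at most $\exp(L^5)$ has a real zero larger than $1-c/L^5$. If it exists, let $p_*$ be the largest prime factor of its conductor. Otherwise, let $p_*$ be a prime in $[L,2L]$. In both cases $p_*\to\infty$. By~\cite[Ch.~14, 20]{Dav}, every non-principal real character $\chi$ of modulus at most $\exp(L^5)$ and prime to $p_*$ satisfies
\begin{equation}\label{eq:linear}
\sum_{q\le x}\chi(q)\ll x\exp(-L^4)\qquad(x\ge\exp(L^{20})).
\end{equation}
We also use the following consequence of~\cite[Lemma 4]{HB}. For $|a_p|,|b_q|\le1$ supported on primes, $z\geq 2$, and $x\le X^2$,
\begin{equation}\label{eq:jacobi}
\sum_{p,q>z,\ pq\le x}a_pb_q\Big(\frac pq\Big)\ll xz^{-1/32}(\log X)^3.
\end{equation}
From now on, $p_*\notin\cV$, and $\cV$ contains disjoint sets $\cP_1,\dots,\cP_k$ of size $s$. We apply \S\ref{sec:random} with $\cP=\cP_k$ and any fixed $\cZ$.

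\subsection{Equidistribution of Legendre Symbols}

A prime $q$ is \emph{medium} if
\[
\exp(L^{20})<q\le\exp(e^{L-r}).
\]
The \emph{extra} primes of an integer $m$ are $2$ and its prime factors which are not medium. We call $m\le2X$ \emph{regular} if:
\begin{enumerate}
\item[a.] it is prime to $p_*$ and to $\cV$, and no prime larger than $\exp(L^4)$ divides it twice;
\item[b.] it has $N+1$ medium prime factors, where $L/2\le N\le2L$, with at least $\lambda$ in each of $\cR$ and $\cR'$;
\item[c.] it has $r'\le2r$ extra primes.
\end{enumerate}
A \emph{labelling} lists the extra primes as $p_1=2,p_2,\dots,p_{r'}$, and the medium factors as $\mathbf q=(q_0,\dots,q_N)$ with $q_1,\dots,q_\lambda\in\cR$ and $q_{\lambda+1},\dots,q_{2\lambda}\in\cR'$. Its \emph{type} records which $p_j$ lie in $S(m)$ and, for these, whether $p_j^*$ is $p_j$, $-p_j$, or $-1$ modulo squares. For given $r'$ there are at most $2^{4r}$ types.

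The datum of a labelled integer is defined as follows. The matrix $R$ is the block of $M(m)\bmod2$ indexed by $q_1,\dots,q_N$. The borders are the corresponding parts of the rows and columns of the extra primes in $S(m)$. The vectors are given by $(-1)^{x_v(i)}=(\frac v{q_i})$. We call a labelling \emph{good} if its datum is good, and we call $m$ good if it is regular and has a good labelling.

For $e\subset\cV$, write $em=m\prod_{v\in e}v$. Since each $v\equiv1\bmod4$, we have $S(em)=S(m)\cup e$. By Lemma~\ref{lem:redei}, deleting the row and column $q_0$ from $M(em)\bmod2$ gives, after reordering, a matrix $\mathsf M(e,\mathsf C_e)$.

The \emph{symbols of $\mathbf q$} are $(q_j^*/q_i)$ for $0\le j<i\le N$, and $(v/q_i)$ for $v\in\cV\cup\{-1\}$ and $1\le i\le N$. The symbols of a labelled integer also include the $(p_j/q_i)$ for $1\le i\le N$.

\begin{lemma}\label{lem:symbols}
Fix $N$ and $r'$, and let $\varpi$ be a non-empty product of symbols.
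\begin{enumerate}
\item[a.] If $\varpi$ involves only symbols of $\mathbf q$, then the sum of $\varpi/(q_0\cdots q_N)$ over all tuples of distinct medium primes is $O(\exp(-L^3))$.
\item[b.] For $x\le2X$, the sum over regular $m\le x$ with these $N,r'$ of the mean of $\varpi$ over labellings is $O(x\exp(-L^3))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (b). Fix the $\exp(L^4)$-smooth part of $m$ and the labels of its primes. For each other label, fix whether the prime lies in $\cR$, in $\cR'$, or in neither. The number of labellings is now constant.

If $\varpi$ contains a symbol between two primes larger than $\exp(L^4)$, fix all other primes and apply~\eqref{eq:jacobi}. Otherwise $\varpi=\prod\chi_i(q_i)$, where some $\chi_i$ is a non-principal character as in~\eqref{eq:linear}. Fix all primes except that $q_i$ and apply~\eqref{eq:linear}. The $O(L)$ values excluded by distinctness are negligible.

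Either way, the inner sum is $O(x\exp(-L^4/40)/m')$, where $m'$ is the fixed part of $m$. The sum of $1/m'$ over all the fixed choices is $\exp(O(L\log L))$. This proves (b), and (a) follows in the same way after partial summation.
\end{proof}

\begin{lemma}\label{lem:most-good}
For $X^{1/2}\le x\le2X$, all but $O(x/r)$ of the integers $m\le x$ prime to $p_*$ and $\cV$ are good.
\end{lemma}

\begin{proof}
The Tur\'an--Kubilius inequality shows that all but $O(x/r)$ are regular. Fix $N,r'$. The datum is a function of the type and of the $O(L^2)$ symbols. For a fixed type, uniform symbols produce a random datum. Indeed, quadratic reciprocity gives $R+R^\top=\mathsf A$, and the symbols $(q_0^*/q_i)$ make the diagonal of $R$ uniform.

By Proposition~\ref{prop:good-data}, the symbol vectors which give a bad datum for some type have density at most $2^{-r}$. Expand the indicator of this set in characters and apply Lemma~\ref{lem:symbols}(b).
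\end{proof}

\subsection{Transcripts}

Let $m$ be a labelled integer, and write $\bar\phi$ for the image of $\phi\in\mathfrak F$ in $G$. The elements $\Delta_T=\prod_{v\in T}(\bar\tau_v-1)$, $T\subset\cV$, form a basis of $\Z[G]$. For distinct $p,q\in S(m)\cup\cV$, apply the ring homomorphism $\phi\mapsto\chi_m(\phi)\bar\phi$ to $\partial_q\phi_p$, and write the result as $\sum_T\mu_{pq}(T)\Delta_T$. When $q=2$, we use instead the sum of the $\partial_\iota\phi_p$ over $\iota\in\{-1,2\}$ with $\chi_m(\tau_\iota)=-1$. Evaluating at the character $\chi_{em}\chi_m$ of $G$ gives
\begin{equation}\label{eq:expansion}
M(em)_{pq}=\sum_{T\subset e}(-2)^{\#T}\mu_{pq}(T)\qquad(p\ne q\text{ in }S(em)).
\end{equation}
For odd $p,q$, the residue $\mu_{pq}(T)\bmod2$ is the coefficient $[p,q]_T$ of $\Delta_T$ in $[p,q]$. In particular, it does not depend on the other primes of $m$.

Call $(p,q,T)$ \emph{free} if $\#T=k-1$, $T\cap\cZ=\emptyset$, and neither $p$ nor $q$ is extra. The \emph{transcript} $\xi$ of $m$ refers to the primes of $m$ by their labels only. It records:
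\begin{enumerate}
\item[a.] $N$, $r'$, the type, the relative order of all labelled primes and elements of $\cV$, and the symbols $(\frac{-m}v)$ for $v\in\cV$;
\item[b.] $\mu_{pq}(T)\bmod2^k$ for each triple with $\#T\le k-1$ which is not free.
\end{enumerate}
This takes $O(L\log L+rL^2s^{k-2}+rLs^{k-1})$ bits. The number of transcripts is therefore at most $e^\beta$, where
\begin{equation}\label{eq:beta}
\beta:=s^kL^{0.025}.
\end{equation}
By~\eqref{eq:expansion}, $\xi$ determines every $M(em)\bmod2^{k-1}$, and the pair $(\xi,\mathbf q)$ determines every $M(em)\bmod2^k$.

\begin{proposition}\label{prop:vertex}
Let $\cE$ be a family of subsets $e\subset\cV$ of size at most $k+J$, each meeting every $\cP_j$ in one element. Suppose that at most $t$ members have any given intersection with $\cP_1\cup\dots\cup\cP_k$. For each transcript $\xi$, there is a subfamily $\cE_\xi$ omitting at most $s^k$ members such that
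\[
\sum_{\mathbf q}\frac1{q_0\cdots q_N}\prod_{e\in\cE_\xi}\big(1+c_eF_1(em)\big)\le L^{3L}
\]
for all $c_e\in[-1,1]$. The sum is over those $\mathbf q$ for which $(\xi,\mathbf q)$ comes from a good labelling of some integer $m$.
\end{proposition}

\begin{proof}[Proof for $k=1$]
Take $\cE_\xi=\cE$. The transcript determines the borders $Y,Y'$ and every corner $\mathsf C_e$. (For the diagonal entry at $v\in e$, we use the recorded symbol $(\frac{-m}v)$.) The rest of the datum is a function of $\xi$ and the symbols of $\mathbf q$. We may thus majorize the product by the non-negative function of the symbols
\[
\Psi=\one_{\text{(G1)}}\prod_{e\in\cE}\big(1+c_ef(\mathsf M(e,\mathsf C_e))\big)\le2^{st},
\]
and extend the sum to all tuples of distinct medium primes.

Property (G1) depends only on the background. For uniform symbols, the $x_p$ with $p\in\cP$ are independent of the background and of each other. Group the factors according to $e\cap\cP$ and expand each group. By (G1), the mean of $\Psi$ is at most $(1+2^t\cdot2^{-t})^s=2^s$. Expanding $\Psi$ in characters and applying Lemma~\ref{lem:symbols}(a) bounds the sum by $2^sL^{N+1}+1$.
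\end{proof}

\begin{proof}[Proof for $k\ge2$]
Now $\xi$ determines the entire datum, which we may assume is good. It also determines $\rho_j(em)$ for $j<k$. We ignore those $e$ for which these ranks force $F_1(em)=0$.

For the others, let $\Theta_e=\sum\Xi_{ab}u_a\otimes w_b \bmod 2$, using the vectors from~\eqref{eq:Bk} extended by zero to all of $S(em)$. This tensor is determined by $\xi$. Modulo $2$, the matrix $M(em)$ has an all-ones right null vector, and it has the left null vector given by Lemma~\ref{lem:redei}. Both equal $1$ at every odd prime of $S(em)$. It follows that the extended $u_a,w_b$ are null vectors of $M(em)\bmod2$. Adding multiples of the two special vectors, we can make them vanish at $q_0$ instead of the last prime. This preserves their independence and does not change~\eqref{eq:theta-tilde}. Thus $\widetilde\Theta_e$ comes from a null tensor of $\mathsf M(e,\mathsf C_e)$.

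For each $T\in\cP_1\times\dots\times\cP_{k-1}$, viewed as a subset of $\cV$, apply (G2) to the members $e\supset T$. After at most $s$ of them are removed, their $\widetilde\Theta_e$ are independent. Let $\cE_\xi$ be what remains of $\cE$.

The transcript determines the Frobenius element $\sigma_i\in G$ of each $q_i$. Fix $1\le i\le\lambda<i'\le2\lambda$. By (G3), there is a projection
\[
\pi_{ii'}:G\to G_0=\langle\bar\tau_v:v\in\cV\setminus\cZ\rangle
\]
which kills $\sigma_i$ and $\sigma_{i'}$. It fixes $\Delta_{T'}$ when $T'\cap\cZ=\emptyset$, and it preserves the powers of the augmentation ideal of $\F_2[G]$. For free $(p,q,T)$, the difference $[p,q]_T-(\pi_{ii'}[p,q])_T$ is therefore a combination of coefficients $[p,q]_{T'}$ with $\#T'\le k-1$ and $T'\cap\cZ\ne\emptyset$. These are recorded in $\xi$.

Put $\langle p,q\rangle=\pi_{ii'}[p,q]$ if the labels $\{p,q\}$ form such a pair $\{q_i,q_{i'}\}$, and $\langle p,q\rangle=[p,q]$ otherwise. Since the rows of $M(em)$ sum to zero, \eqref{eq:Bk} and~\eqref{eq:expansion} give $F_1(em)=\pm(-1)^{\Psi_e(\mathbf q)}$, with a sign determined by $\xi$ and $e$, where
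\[
\Psi_e(\mathbf q)=\sum_{\substack{(p,q,T)\text{ free}\\ p,q\in S(em),\ T\subset e}}\big(\Theta_e(p,q)+\Theta_e(p,p)\big)\langle p,q\rangle_T.
\]
This formula makes sense for any tuple of medium primes, distinct or not. By positivity, we may let each $q_i$ run independently over the medium primes with Frobenius $\sigma_i$, subject only to the conditions involving $\cR$ and $\cR'$.

Expand the product over $e$. The empty term contributes at most $L^{N+1}$. Given a non-empty subfamily $\cE'$, choose $T\in\cP_1\times\dots\times\cP_{k-1}$ contained in one of its members. By independence, there is a pair $(i,i')$ with
\begin{equation}\label{eq:nonzero}
\sum_{e\in\cE',\ e\supset T}\widetilde\Theta_e(i,i')=1.
\end{equation}
Fix all primes except $q_i,q_{i'}$. The terms of $\sum_{e\in\cE'}\Psi_e$ which involve both primes total
\[
\alpha(\pi_{ii'}[q_i,q_{i'}])+\alpha'(\pi_{ii'}[q_{i'},q_i])
\]
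for certain linear forms $\alpha,\alpha'$. The value $(\alpha+\alpha')(\Delta_T)$ is the left side of~\eqref{eq:nonzero}, so $\alpha\ne\alpha'$. By Proposition~\ref{prop:bilinear}, $\cE'$ contributes at most $L^{N-1}\exp(-e^{L/5})$. There are at most $2^{s^kt}$ subfamilies, so the full sum is at most $L^{N+1}+1$.
\end{proof}

\section{A Divisibility Hypergraph}\label{sec:hypergraph}

\subsection{Edges}

A \emph{block} is the set of primes $p\equiv1\bmod4$, $p\ne p_*$, in an interval $(2^j,2^{j+1}]$. By Mertens' theorem, we may choose pairwise disjoint unions of blocks
\[
\cP_{ij}^*\subset(L^2,L^{J_0}]\quad(j\le k),\qquad \cQ_{ij}^*\subset\big(L^J,\exp((\log L)^{1.1})\big]\quad(j\le J)
\]
for $i\le g$, so that $\sum1/p\to\infty$ on each $\cP_{ij}^*$ and $\sum1/p\ge J^2$ on each $\cQ_{ij}^*$. Cut each block of $\cP_{ij}^*$ into pieces of size $s$, discarding the remainder.

Let $w(n)$ be the number of ways to choose a prime divisor of $n+h_i$ from each $\cP_{ij}^*$ and each $\cQ_{ij}^*$, for all $i$. Let $\Lambda$ run over the sums of reciprocals of these sets. By the Chinese remainder theorem, $w$ has mean $\prod\Lambda$ and mean square at most $\prod(\Lambda^2+\Lambda)$ on $[1,X]$, up to errors $X^{-1+o(1)}$. As $\sum1/\Lambda=o(1)$, the function $w/\prod\Lambda$ tends to $1$ in mean square. It therefore suffices to prove Proposition~\ref{prop:correlation} with this weight.

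Choose one piece $\cP_{ij}\subset\cP_{ij}^*$ and one block $\cQ_{ij}\subset\cQ_{ij}^*$ for each pair of indices, and call their elements \emph{pool primes}. All estimates below are uniform in this choice. Let $A_i$ and $B_i$ be the products over $j$ of the lower endpoints of the dyadic intervals containing $\cP_{ij}$ and $\cQ_{ij}$, respectively. Put
\[
A=\prod_iA_i,\qquad t_0=\frac t{(\log L)^2},\qquad\kappa_i=\big\lceil(t_0A/A_i)^{1/J}\big\rceil.
\]
Since $A\le L^{gkJ_0}$ and $J=J_0^2$, we have $\kappa_i=L^{o(1)}$.

An \emph{edge} is a tuple $(n,\mathbf a,\mathbf b,d)$ with $n\le X$, in which:
\begin{enumerate}
\item[a.] $a_i$ is a product of one prime from each $\cP_{ij}$, and $b_i$ is a product of one prime from each $\cQ_{ij}$;
\item[b.] $n+h_i=a_ib_im_i$ for an integer $m_i$;
\item[c.] $d$ is a product of $\kappa_i-1$ distinct primes from every $\cQ_{ij}$, for all $i$ and $j$, none of which divides $b_1\cdots b_g$.
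\end{enumerate}
Let $E$ be the number of edges. Each triple $(n,\mathbf a,\mathbf b)$ has the same number of completions $d$. Summing over the choices of pools, we see that Proposition~\ref{prop:correlation} follows from
\begin{equation}\label{eq:goal}
\sum_{\text{edges}}F(n)=o(E).
\end{equation}

\subsection{Vertices}

The \emph{$i$-th vertex} of an edge is the tuple
\[
\big(i,\ m_i,\ db_i,\ (a_j)_{j\ne i}\big).
\]
A \emph{cell} is such a vertex together with a value of $a_i$. A \emph{candidate} is any tuple $(i,m,D,(a_j)_{j\ne i})$ in which $m\le2X/(A_iB_i)$ and $D$ and the $a_j$ have the shapes of $db_i$ and $a_j$ above. Let $V$ be the number of candidates.

\begin{lemma}\label{lem:hypergraph}
We have $Vs^kt\le EL^{o(1)}$. After $o(E)$ edges are discarded, every $m_i$ is prime to $p_*$ and to all pool primes, and each cell lies on at most $t$ edges.
\end{lemma}

\begin{proof}
Put $\mathcal D=\prod_{i,j}\binom{\#\cQ_{ij}}{\kappa_i-1}$. Each $\cQ_{ij}$ has $\sum1/p\gg(\log L)^{-1.1}$, and $(\log L)^{O(J)}=L^{o(1)}$. Hence $E\ge L^{-o(1)}Xs^{gk}\mathcal D/A$. For a given $i$, there are at most $\mathcal DB_i\kappa_i^{-J}$ values of $D$. The number of candidates with this $i$ is thus at most
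\[
\frac{2X}{A_iB_i}\cdot\frac{\mathcal DB_i}{\kappa_i^J}\cdot s^{(g-1)k}\le\frac{2Xs^{gk}\mathcal D}{A\,s^kt_0}.
\]
This proves the first claim.

If $p$ is $p_*$ or a pool prime, then $p\mid m_i$ for a proportion $O(1/p)$ of the edges. These proportions sum to $O(1/p_*+J/\log L)=o(1)$, and we discard all such edges. An edge in a given cell is now determined by $b_i$. Indeed, $b_i$ determines $d$ and $n$, and $n$ determines the other $b_j$.

Put $Q=\prod_{j\ne i}a_j$, so that $A/A_i\le Q\le L^J$. Two edges in one cell have $n\equiv n'\bmod Q$. Since $a_im_i$ is prime to $Q$, they satisfy
\[
b_i'\mid db_i,\qquad b_i'\equiv b_i\bmod Q.
\]
Fix $(n,\mathbf a,\mathbf b)$, choose $d$ uniformly, and count such $b_i'\ne b_i$. Suppose $b_i'$ differs from $b_i$ in a given non-empty set $\mathcal J$ of positions. It then divides $db_i$ with probability $\prod_{j\in\mathcal J}(\kappa_i-1)/(\#\cQ_{ij}-1)$. Counting integers in a residue class in one of these positions shows that a proportion $O((\log L)^{1.1}/Q)$ of these $b_i'$ satisfy the congruence. Summing over $\mathcal J$, the expected count is
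\[
\ll\kappa_i^J(\log L)^{1.1}/Q\ll2^Jt_0(\log L)^{1.1}=o(t).
\]
By Markov's inequality, only $o(E)$ edges lie in a cell with more than $t$ edges. We discard these as well.
\end{proof}

From now on we use only the remaining edges and their vertices. To an $i$-th vertex we attach the set $\cV$ consisting of the primes in $\cP_{i1},\dots,\cP_{ik}$ and the prime factors of $db_i$. Its edges correspond to distinct subsets $e\subset\cV$, namely the sets of primes dividing $a_ib_i$, and $n+h_i=em_i$. These subsets form a family $\cE$ as in Proposition~\ref{prop:vertex}.

\subsection{Windows}

Give each edge the dilation $\delta=d/(a_1\cdots a_g)$, and place its $i$-th vertex at the rational number
\[
\nu=\delta(n+h_i)=\frac{db_im_i}{\prod_{j\ne i}a_j}.
\]
By the coprimality in Lemma~\ref{lem:hypergraph}, this fraction is reduced and determines the vertex.

Let $H_0=(1+\max h_i)\max d$. Since $\kappa_i=L^{o(1)}$, we have $H_0\le\exp(L^{o(1)})$. A \emph{window} is a non-empty set consisting of all edges with a given value of $\lfloor\delta n/H_0\rfloor$. Each vertex occurs in at most three windows. The vertices of a window $\mathcal W$ lie in an interval of length $3H_0$ and have denominators at most $L^J$. Their number therefore satisfies
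\begin{equation}\label{eq:window-size}
V_{\mathcal W}\le\exp(L^{o(1)}),
\end{equation}
and the difference of any two of them has numerator at most $\exp(L^{o(1)})$.

\section{Applying the Transcript Bound}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:correlation}]
Let $W=X^{o(1)}$ be the product of $p_*$, the period of $F_0$, and the squares of all pool primes. Let $y$ be a uniform integer in $[0,X^{1/2})$. On each edge, replace $n$ by $n(y)=n+yW/\delta$. This moves every vertex $\nu$ to $\nu+Wy$, and replaces its cofactor by
\begin{equation}\label{eq:linear-form}
m_\nu(y)=m_i+y\,\frac W{db_i}\prod_{j\ne i}a_j.
\end{equation}
The new cofactor is still prime to $p_*$ and the pool primes, and $F_0(n(y))=F_0(n)$.

Before any edges were discarded, $n$ ran through a progression in $[1,X]$ for each fixed $(\mathbf a,\mathbf b,d)$. The shift $yW/\delta$ is a multiple of its modulus and is at most $X^{1/2+o(1)}$. So~\eqref{eq:goal} is equivalent to $\E_y\sum F(n(y))=o(E)$.

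For each $\cV$, fix a good labelling of every good integer. Call an edge \emph{active} at $y$ if the cofactors $m_\nu(y)$ at all its vertices are good and, at its first vertex, its subset $e$ lies in $\cE_\xi$. Here $\xi$ is the transcript of the cofactor $m_\nu(y)$ at that vertex.

For fixed $y$, the moved vertices are distinct candidates. By Lemma~\ref{lem:most-good}, only $O(V/r)$ of them have a cofactor which is not good. Each vertex lies on at most $s^kt$ edges. The number of inactive edges is thus $O(Vs^kt/r+Vs^k)$, which is $o(E)$ by Lemma~\ref{lem:hypergraph}.

Fix $\eta\in[-\frac12,\frac12]$ and a window $\mathcal W$. Let $\Pi(y)$ be the product of $1+\eta F(n(y))$ over its active edges. We claim that
\begin{equation}\label{eq:exponential-moment}
\E_y\Pi(y)\le\exp(2\beta V_{\mathcal W}).
\end{equation}

A \emph{description} of $\mathcal W$ assigns to each vertex either the mark ``not good'' or a pair $(\xi,\mathbf q)$ coming from a good labelling. Each $y$ gives a description. Any description determines a set of active edges and the values of the $F_i$ on them, and hence a non-negative value of $\Pi$.

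No medium prime divides a slope in~\eqref{eq:linear-form}. Nor can a medium prime divide the cofactors at two distinct vertices $\nu,\nu'$ of $\mathcal W$, since it would then divide the numerator of $\nu-\nu'$. By~\eqref{eq:window-size}, the product $P$ of all medium primes listed in a description satisfies
\[
\log P\le(2L+1)V_{\mathcal W}\,e^{-r}\log X=o(\log X).
\]
A description thus confines $y$ to at most one class modulo $P$, and it occurs with probability at most $2/P$. Hence $\E_y\Pi(y)$ is at most the sum of $2\Pi/P$ over all descriptions.

Fix the description at all $i$-th vertices with $i\ge2$. Then $\Pi$ factors over the first vertices. The factor at a first vertex is $1$ if it is marked, and otherwise has the form
\[
\prod_{e\in\cE_\xi}\big(1+c_eF_1(em)\big),\qquad|c_e|\le1.
\]
Here $c_e=0$ for edges which lie outside $\mathcal W$ or have another vertex marked. By Proposition~\ref{prop:vertex} and~\eqref{eq:beta}, the weighted sum over the possibilities at each first vertex is at most $1+e^\beta L^{3L}$. The same bound holds trivially at every other vertex. Since $L\log L=o(\beta)$, this proves~\eqref{eq:exponential-moment}.

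Apply Jensen's inequality to~\eqref{eq:exponential-moment}, use $\log(1+z)\ge z-z^2$ for $|z|\le\frac12$, and sum over windows. We obtain
\[
\eta\,\E_y\sum_{\text{active edges}}F(n(y))\le\eta^2E+6\beta V.
\]
By~\eqref{eq:beta} and Lemma~\ref{lem:hypergraph}, $\beta V\le EL^{-0.005+o(1)}$. Taking $\eta=\pm L^{-0.001}$ proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F_0$ be the indicator of the progression. Any shift may play the role of $h_1$ in Proposition~\ref{prop:correlation}. Applying the case $k=1$ to each shift in turn shows that the ranks $\rho_1(n+h_i)$ are asymptotically independent, each with law $\mathsf P(\,\cdot\mid\infty)$.

Now let $k\ge2$, and fix the ranks $\rho_j(n+h_i)$ for all $i$ and all $j<k$. On the corresponding set of $n$, Proposition~\ref{prop:correlation} shows that every non-trivial character of the tuple $(\mathsf B_k(n+h_i))_{i\le g}$ has sum $o(X)$. This tuple is therefore equidistributed. By induction on $k$, the sequences $(\rho_j(n+h_i))_{j\le k}$ are asymptotically independent, and each equals $(\rho_1,\dots,\rho_k)$ with limiting probability
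\[
\mathsf P(\rho_1\mid\infty)\prod_{j=2}^k\mathsf P(\rho_j\mid\rho_{j-1}).
\]

Choose $k$ so that $2^{k-1}$ kills every $\Gamma_i$. The condition $\cG(n+h_i)\cong\Gamma_i$ is then equivalent to prescribing the first $k$ ranks. The displayed product is also the limiting probability of these ranks for the cokernel of a large Haar-random square matrix over $\Z_2$. By Friedman and Washington~\cite{FW}, that cokernel has limiting law $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:short}]
Put $a(n)=\one_{\cG(n)\cong\Gamma}-\mu(\Gamma)$. For fixed $h'$, Theorem~\ref{thm:main} shows that $\frac1{h'}\sum_{1\le j\le h'}a(x+j)$ has mean square at most $1/h'+o(1)$ over $x\le2X$. Divide an interval of length $h$ into pieces of length $h'$. The mean over $x\le X$ of $|\frac1h\sum_{x<n\le x+h}a(n)|$ is then $O(h'^{-1/2})+o(1)$. Now let $h'\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hurwitz}]
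We first recall why $H(n)/\sqrt n$ is a limit in mean square of periodic functions. The class number formula gives
\[
\frac{\pi H(n)}{\sqrt n}=\sum_f\frac1fL\big(1,(\tfrac{-n/f^2}{\cdot})\big),
\]
where $f$ runs over the integers for which $-n/f^2$ is a discriminant. For discriminants $-X\le D<0$, the P\'olya--Vinogradov inequality lets us truncate $\sum_j(\frac Dj)/j$ at $j=X^{2/3}$ with error $o(1)$. By a second application, the terms with $j>j_0$ have mean square
\[
\ll\sum_{\substack{j,j'>j_0\\ jj'=\square}}\frac1{jj'}+X^{-1/3}\log X\ll j_0^{-1/2}+o(1).
\]
The remaining terms are periodic in $D$. The $f$-th summand above has mean square $O(f^{-4})$ over $n\le X$, so the sum over $f$ may also be truncated.

It follows that $H(n)H(n+\ell)/\sqrt{n(n+\ell)}$ is a limit in mean of periodic functions. By Theorem~\ref{thm:main} in progressions, its product with
\[
\one_{\cG(n)\cong\Gamma_1}\one_{\cG(n+\ell)\cong\Gamma_2}-\mu(\Gamma_1)\mu(\Gamma_2)
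\]
has mean value zero. Partial summation and~\eqref{eq:walker} complete the proof.
\end{proof}

\end{document}
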